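\documentclass[11pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the size of depth-two threshold circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many threshold gates are needed to compute a Boolean function of $n$
variables? For unrestricted depth, Nechiporuk and Lupanov answered this
question more than fifty years ago. For depth two, the standard bounds,
$\Omega(2^n/n^2)$ and $O(2^n/n)$, differ by a factor of $n$. We close this
gap. For large $n$, every function can be computed with at most
$10\cdot 2^n/n^2$ hidden gates, and for almost every function the minimum is
$(1+o(1))2^n/n^2$. The same bounds hold for ReLU networks with one hidden
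layer, and for the number of hyperplanes needed to cover a subset of the cube
exactly.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q_n=\{0,1\}^n$, and fix a function $\varphi\colon\RR\to\RR$, called the
activation. A {\em network of width $w$} is an expression
\[
G(x)=c_0+\sum_{j=1}^w c_j\,\varphi(h_j(x)),
\]
where the $c_j$ are real numbers and the $h_j$ are affine functions on $\RR^n$.
The functions $\varphi(h_j(x))$ are its {\em units}. The network {\em computes}
$f\colon Q_n\to\{0,1\}$ if the points of $Q_n$ with $G(x)>0$ are exactly those
with $f(x)=1$.

We consider two activations. The first is the {\em step}, which is $1$ for
$t>0$ and $0$ otherwise. With this choice a network is a threshold circuit of
depth two, with $w$ hidden gates and one output gate. The second is the
{\em ReLU}, $\varphi(t)=\max(t,0)$. In either case we write $W(f)$ for the
least width of a network computing $f$. The problem is to find how large $W(f)$
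is, both for the worst $f$ and for a typical one.

For threshold circuits of unrestricted depth the answer is classical.
Nechiporuk~\cite{Ne} found the order of magnitude of the largest number of
gates needed, and Lupanov~\cite{Lu73} showed that it is asymptotic to
$2\sqrt{2^n/n}$. In depth two, counting arguments of a familiar kind
(see~\cite{SRK}) give $W(f)=\Omega(2^n/n^2)$ for almost all $f$. The best upper
bound that we know of in the literature is $O(2^n/n)$, obtained by covering the
cube with Hamming balls of radius one and treating each ball separately.

The same gap occurs in a geometric problem. An {\em exact cover} of
$X\subset Q_n$ is a set of hyperplanes whose union meets $Q_n$ precisely in
$X$. Aaronson, Groenland, Grzesik, Johnston and Kielak~\cite{AGGJK} showed that
the number of hyperplanes needed for the worst $X$ lies between $2^{n-2}/n^2$
and $2^{n+1}/n$. In these upper bounds, as in Baum's construction for points in
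general position~\cite{Ba}, each unit or hyperplane takes care of about $n$
points. Sakurai~\cite{Sa} showed that a threshold network of large width can do
better than this, but on a specially chosen set of real inputs.

We show that the counting bound is the truth. For large $n$, every $f$
satisfies $W(f)\le 10\cdot 2^n/n^2$, and almost every $f$ satisfies
$W(f)=(1+o(1))2^n/n^2$. The networks we construct satisfy $G=f$ on $Q_n$,
although they have only $O(2^n/n)$ real parameters. We do not determine the
leading constant for the worst function, which we leave between $1$ and $10$.

The proof has two parts. In Section~\ref{flats} we partition an arbitrary
subset of the cube into $O(2^n/n^2)$ affine sections of the cube. To do so, we
apply twice, on different scales, Lupanov's device of grouping together the
rows of a table which show the same pattern~\cite{Lu56}. The sharp constant
comes from Odlyzko's theorem on spans of random sign vectors~\cite{Od}, which
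is also the basis of Zuev's count of threshold functions~\cite{Zu}. In
Section~\ref{networks} we show that each section costs asymptotically one unit,
and we prove the matching lower bound.

Throughout, $\log$ is the logarithm to base $2$, $\ln$ is the natural
logarithm, and $\dist$ is Hamming distance.

\section{Flats}\label{flats}

A {\em flat} of $Q_n$ is a nonempty set $F\subset Q_n$ whose real affine hull
contains no further point of $Q_n$. Single points are flats. If $F$ is a flat
of $Q_m$ and $F'$ is a flat of $Q_{m'}$, then $F\times F'$ is a flat of
$Q_{m+m'}$, since its affine hull is the product of the two affine hulls. For
$X\subset Q_n$, let $p(X)$ be the least number of parts in a partition of $X$
into flats, with $p(\emptyset)=0$. This section is devoted to the following
theorem.

\begin{thm}\label{partition}
The following hold for all sufficiently large $n$.
\begin{enumerate}
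\item[(a)] Every $X\subset Q_n$ satisfies $p(X)\le 9.95\cdot 2^n/n^2$.
\item[(b)] There is a number $B_n=(1+O(1/\log n))\,2^n/n^2$ such that a
uniformly random subset $X$ of $Q_n$ satisfies
\[
\EE\max(p(X)-B_n,\,0)\le 2^n/n^4.
\]
\end{enumerate}
\end{thm}

Our flats will be products of three factors, which typically have on the order
of $n$, $n^{1/3}$ and $n^{2/3}$ points. The last two factors together use only
$O(n^{2/3})$ coordinates, so nearly all coordinates remain available for the
first.

\subsection{Flats in arbitrary sets}

Call a nonempty set $\{v_1,\ldots,v_k\}\subset Q_N$ a {\em star} if there are a
set $J$ of coordinates and a point $c\in\{0,1\}^J$ such that the projections of
$v_1,\ldots,v_k$ to $J$ are distinct points at distance $1$ from $c$. Single
points are stars, and so are nonempty subsets of stars.

Every star is a flat. Indeed, after reflecting some coordinates we may assume
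that $c=0$, so that the $v_i$ project to distinct standard basis vectors. Each
coefficient of an affine combination $\sum\lambda_iv_i$ is then one of its
coordinates. If the combination lies in $Q_N$, the $\lambda_i$ are zeros and
ones with sum $1$, so the combination is one of the $v_i$.

The next lemma is a relative of the Sauer--Shelah lemma. Its proof uses the
averaged entropies introduced by Han~\cite{Ha}.

\begin{lem}\label{stars}
Let $1\le k\le N$. Every set $A\subset Q_N$ can be partitioned into at most
$|A|/k$ stars of size $k$ and at most $2^{k(1+\ln(N/k))}$ single points.
\end{lem}

\begin{proof}
Remove stars of size $k$ from $A$ for as long as possible. It suffices to show
that a nonempty set $A$ containing no such star has
$\log|A|\le k(1+\ln(N/k))$.

For a set $J$ of coordinates, let $A_J$ be the projection of $A$ to $J$. Each
point of $A_J$ has fewer than $k$ neighbors in $A_J$, since $k$ neighbors would
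lift to a star in $A$. Let $Y$ be a uniformly random point of $A$, and let $H$
denote entropy in bits. For $i\in J$, the coordinate $Y_i$ is determined by
$Y_{J\setminus\{i\}}$ unless changing the $i$th coordinate of $Y_J$ gives
another point of $A_J$. So $H(Y_i\mid Y_{J\setminus\{i\}})$ is at most the
probability of the latter event. Summing over $i$ gives
\[
\sum_{i\in J}\bigl(H(Y_J)-H(Y_{J\setminus\{i\}})\bigr)\le\min(|J|,k).
\]
Let $e_j$ be the average of $H(Y_J)$ over all sets $J$ of size $j$. Averaging
the last inequality gives $e_j-e_{j-1}\le\min(1,k/j)$. Since $e_0=0$, we obtain
\[
\log|A|=e_N\le k+\sum_{j=k+1}^N\frac kj\le k+k\ln(N/k).\qedhere
\]
\end{proof}

\subsection{Flats in random sets}

Random points form a flat even when there are almost $N$ of them. This is a weak
form of Odlyzko's theorem~\cite{Od}, and we include his argument for
completeness. It uses the inequality of Erd\H{o}s~\cite{Er}: if
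$\lambda_1,\ldots,\lambda_m$ are nonzero real numbers, then the sum
$\sum\pm\lambda_i$, with independent uniform signs, takes any given value with
probability at most $2^{-m}\binom{m}{\lfloor m/2\rfloor}$.

\begin{lem}[Odlyzko]\label{odlyzko}
Let $N$ be sufficiently large and let $1\le k\le N-20N/\log N$. A uniformly
random $k$-element subset of $Q_N$ is a flat with probability at least
$1-2^{-\sqrt N}$.
\end{lem}

\begin{proof}
Identify $Q_N$ affinely with $\{\pm1\}^N$, and choose $v_1,\ldots,v_k$
independently and uniformly. It is enough to show that, with the stated
probability, they are linearly independent and form a flat. A linear subspace
of dimension $j$ contains at most $2^j$ sign vectors, so the probability of
linear dependence is at most $2^{k-N}$.

Suppose that the vectors are linearly independent and that their affine hull
contains a further sign vector $u$. Write $u=\sum_{i\in I}\lambda_iv_i$ as an
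affine combination with all $\lambda_i\ne0$, and put $m=|I|$. A line contains
at most two sign vectors, so $m\ge3$. There is a set $J$ of $m$ coordinates on
which the $v_i$, $i\in I$, remain linearly independent.

Now fix $I$, $J$ and the restriction of $u$ to $J$, and reveal the coordinates
in $J$ of the $v_i$. If the event just described is still possible, these data
determine the nonzero numbers $\lambda_i$. In each of the other $N-m$
coordinates, independently, the probability that $\sum\lambda_iv_i$ equals $1$
or $-1$ is at most
\[
2\cdot2^{-m}\binom{m}{\lfloor m/2\rfloor}\le\min(3/4,\,2/\sqrt m).
\]
The probability of the event is therefore at most
\[
\sum_{m=3}^k\binom km\binom Nm2^m\min(3/4,\,2/\sqrt m)^{N-m}.
\]
Each term with $m\le\sqrt N$ is at most $2^{o(N)}(3/4)^N$. Each other term is
at most $8^N(2N^{-1/4})^{N-k}\le2^{-2N+o(N)}$. The total probability of failure
is thus at most $2^{-20N/\log N}+2^{-\Omega(N)}$, which is less than
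$2^{-\sqrt N}$.
\end{proof}

\subsection{A dictionary of flats}

We next construct a small family of flats from which every subset of a
low-dimensional cube can be assembled. A subset of $Q_d$ is described by $2^d$
bits. In the following lemma, listing its flats takes only $(1+o(1))2^d$ bits,
so essentially nothing is wasted.

\begin{lem}\label{dictionary}
For every sufficiently large integer $q$, there are an integer $d\le4q^2$ and a
family $\mathcal D$ of flats of $Q_d$, with
\[
\log|\mathcal D|\le q^3+O(q^2\log q),
\]
such that every subset of $Q_d$ is a disjoint union of at most
$(1+1/q)\,2^d/q^3$ members of $\mathcal D$.
\end{lem}

\begin{proof}
Put
\[
s=q^2,\qquad t=s+\lceil2q\ln q\rceil\le2q^2,\qquad d=t+2s,
\]
and write $Q_d=Q_t\times Q_{2s}$. By Lemma~\ref{stars}, we can partition
$Q_{2s}$ into stars of size $s$ and at most $2^{s(1+\ln2)}\le2^{1.7s}$ single
points. Fix such a partition, and call all of its parts {\em blocks}. The
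number of blocks is at most
\[
2^{2s}/s+2^{1.7s}=(1+o(1/q))\,2^{2s}/s.
\]

Let $\mathcal D$ consist of all products $F\times P$, where $F$ is a flat of
$Q_t$ with at most $q$ points and $P$ is a nonempty subset of a block. Since
$P$ is a star, these products are flats. There are at most $2^{tq}$ choices for
$F$ and at most $2^{3s}$ choices for $P$, which gives the bound on
$|\mathcal D|$.

Now let $Z\subset Q_d$, and fix a block $E$. The {\em pattern} of a point
$b\in Q_t$ on $E$ is the set $\{c\in E:(b,c)\in Z\}$. For each nonempty
$P\subset E$, let $T_P$ be the set of points with pattern $P$. The sets $T_P$
are disjoint, and $Z\cap(Q_t\times E)$ is the disjoint union of the sets
$T_P\times P$.

Apply Lemma~\ref{stars}, with $k=q$, to each $T_P$. In total this produces at
most $2^t/q$ stars of size $q$. There are at most $2^s$ patterns, so the total
number of single points is at most
\[
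2^s\cdot2^{q(1+\ln(t/q))}\le2^{s+q\ln q+2q}\le2^{t-q\ln q+2q}=o(2^t/q^2).
\]
Taking the product of each part with its pattern, we partition
$Z\cap(Q_t\times E)$ into at most $(1+o(1/q))\,2^t/q$ members of $\mathcal D$.
Summing over the blocks gives at most $(1+o(1/q))\,2^d/q^3$ members.
\end{proof}

\subsection{Proof of the partition theorem}

\begin{proof}[Proof of Theorem~\ref{partition}]
Let $q$ be an integer of order $n^{1/3}$, to be chosen below, and take $d$ and
$\mathcal D$ from Lemma~\ref{dictionary}. Write $Q_n=Q_N\times Q_d$, so that
$N=n-O(n^{2/3})$. For each subset of $Q_d$, fix once and for all a partition as
in that lemma.

Given $X\subset Q_n$ and $a\in Q_N$, call $X_a=\{u:(a,u)\in X\}$ the {\em row}
of $a$. For $D\in\mathcal D$, let $A_D$ be the set of all $a$ such that $D$ is
a part of the fixed partition of $X_a$. Then $X$ is the disjoint union of the
sets $A_D\times D$. Since products of flats are flats, we have
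\begin{equation}\label{rows}
p(X)\le\sum_{D\in\mathcal D}p(A_D),\qquad\text{and also}\qquad
\sum_{D\in\mathcal D}|A_D|\le\Bigl(1+\frac1q\Bigr)\frac{2^n}{q^3}.
\end{equation}

For (a), take $q=\lfloor(0.36n)^{1/3}\rfloor$ and $k=\lceil0.28N\rceil$. Then
$|\mathcal D|\le2^{0.36n+o(n)}$. Since $0.28(1+\ln(1/0.28))<0.637$,
Lemma~\ref{stars} gives $p(A_D)\le|A_D|/k+2^{0.637n}$ for large $n$. By
\eqref{rows},
\[
p(X)\le\frac{1+o(1)}{0.36\cdot0.28}\cdot\frac{2^n}{n^2}+2^{0.997n+o(n)}.
\]
This proves (a), as $1/(0.36\cdot0.28)<9.93$.

For (b), take $q=\lfloor(n-n^{3/4})^{1/3}\rfloor$ and
$k=\lfloor N-20N/\log N\rfloor$. Then $|\mathcal D|\le2^{n-n^{3/4}/2}$ for
large $n$. Define
\[
B_n=\Bigl(1+\frac1q\Bigr)\frac{2^n}{q^3k}
=\Bigl(1+O\Bigl(\frac1{\log n}\Bigr)\Bigr)\frac{2^n}{n^2}.
\]
The rows of a random $X$ are independent and identically distributed. Hence,
for each fixed $D$, the events $a\in A_D$ are independent and have the same
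probability. Conditional on its size, $A_D$ is therefore a uniformly random
subset of $Q_N$ of that size.

Put each $A_D$ in a uniformly random order and cut it into consecutive groups
of $k$ points, leaving fewer than $k$ points over. Conditional on $|A_D|$, each
group is a uniformly random $k$-element subset of $Q_N$. Keep the groups which
are flats, and break everything else into single points. By \eqref{rows}, the
total number of groups kept is at most $B_n$. By Lemma~\ref{odlyzko}, the
expected total number of single points is at most
\[
\sum_{D\in\mathcal D}\bigl(2^{-\sqrt N}\,\EE|A_D|+k\bigr)
\le2^{n-\sqrt N}+n\,2^{n-n^{3/4}/2}\le2^n/n^4.
\]
This proves (b). No independence between different sets $A_D$ is needed.
\end{proof}

\section{Networks}\label{networks}

We now return to networks. We first bound the number of functions that networks
of a given width can compute, and then turn partitions into networks. Both
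arguments apply to both activations.

\subsection{The number of functions of a given width}\label{count}

We use the following standard bound on sign patterns; see
\cite[Chapter~3]{AB}.

\begin{thm}\label{signs}
Let $1\le K\le S$ be integers, and let $V$ be a vector space of real functions
on a set of $S$ points, with $\dim V\le K$. Then there are at most $(eS/K)^K$
distinct sets of the form $\{x:g(x)>0\}$ with $g\in V$.
\end{thm}

Let $n$ be large and let $w\le2^n/n^2$. To a network of width $w$ we associate
the sets $S_j=\{x\in Q_n:h_j(x)>0\}$. By Theorem~\ref{signs}, there are at most
$(e2^n/(n+1))^{n+1}\le2^{n^2}$ possibilities for each of them.

Once these sets are fixed, the restriction of $G$ to $Q_n$ lies in the span of
the functions $1$, $\mathbf 1_{S_j}$ and $x_i\mathbf 1_{S_j}$. This span has
dimension at most $w(n+1)+1\le\lfloor2^{n+1}/n\rfloor$. A second application of
Theorem~\ref{signs} leaves at most $(2n)^{2^{n+1}/n}$ possibilities for the
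function computed. Since we can pad a network with units of coefficient zero,
we conclude that
\begin{equation}\label{few}
\log\bigl|\{f:W(f)\le w\}\bigr|\le wn^2+\frac{3\log n}{n}\,2^n.
\end{equation}

\subsection{From partitions to networks}

For every flat $F$ of $Q_m$, there is an affine function $h_F$ with integer
coefficients whose zero set in $Q_m$ is $F$. To obtain one, take integer affine
equations $g_1=\cdots=g_r=0$ for the affine hull of $F$, and put
$h_F=\sum L^ig_i$ for a sufficiently large integer $L$.

The indicator function of $F$ is then a combination of two step units or of
three ReLU units. This already gives the correct order of magnitude. To get the
constant, we use only one unit for each flat. Such a unit is wrong on one side
of the hyperplane $h_F=0$, but all of these errors can be corrected together at
small cost.

\begin{lem}\label{convert}
Let $n=m+\ell$ with $m,\ell\ge1$, and let
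$f\colon Q_m\times Q_\ell\to\{0,1\}$. For $z\in Q_\ell$, put
$X^z=\{y\in Q_m:f(y,z)=1\}$. For either activation, there is a network $G$ with
$G=f$ on $Q_n$ whose width is at most
\[
2^{m+1}+\sum_{z\in Q_\ell}p(X^z).
\]
\end{lem}

\begin{proof}
For each $z_0\in Q_\ell$, choose a partition of $X^{z_0}$ into $p(X^{z_0})$
flats. For each part $F$, take the unit
\[
\varphi\bigl(2\ell\,h_F(y)+1-2\dist(z,z_0)\bigr).
\]
Fix $y$, and regard this unit as a function of $z$. On $Q_\ell$, the expression
$1-2\dist(z,z_0)$ is affine and has absolute value less than $2\ell$. It equals
$1$ at $z_0$ and is negative elsewhere. Since $h_F(y)$ is an integer, there are
three cases. If $h_F(y)<0$, the unit vanishes. If $h_F(y)=0$, it is the
indicator function of $z_0$. If $h_F(y)>0$, its argument is always positive, so
it is constant in $z$ for the step and affine in $z$ for the ReLU.

The units in the second case add up to $f(y,z)$. Thus the sum of all our units
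is $f(y,z)+\beta_y(z)$, where each $\beta_y$ is a constant for the step and an
affine function for the ReLU.

It remains to subtract, for each $y_0\in Q_m$, the function which equals
$\beta_{y_0}(z)$ when $y=y_0$ and vanishes otherwise. For the step, this
function is $\beta_{y_0}\,\varphi(1-2\dist(y,y_0))$. For the ReLU, it is
\[
\varphi\bigl(\beta_{y_0}(z)-L\dist(y,y_0)\bigr)
-\varphi\bigl(-\beta_{y_0}(z)-L\dist(y,y_0)\bigr),
\]
where $L$ is the maximum of $|\beta_{y_0}|$ on $Q_\ell$. Altogether this takes
at most $2^{m+1}$ further units.
\end{proof}

\subsection{Main Result}

\begin{thm}\label{main}
Let the activation be the step or the ReLU. For all sufficiently large $n$,
every function $f\colon Q_n\to\{0,1\}$ satisfies $W(f)\le10\cdot2^n/n^2$.
Moreover, a fraction $1-o(1)$ of these functions satisfy
\[
\Bigl(1-\frac{4\log n}{n}\Bigr)\frac{2^n}{n^2}\le W(f)\le
\Bigl(1+O\Bigl(\frac1{\log n}\Bigr)\Bigr)\frac{2^n}{n^2}.
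\]
Both upper bounds are achieved by networks which are equal to $f$ on $Q_n$.
\end{thm}

\begin{proof}
By \eqref{few}, the fraction of functions which violate the lower bound is at
most $2^{-2^n(\log n)/n}$.

For the upper bounds, apply Lemma~\ref{convert} with
$\ell=\lceil3\log n\rceil$. Then $m=n-O(\log n)$ and $2^{m+1}\le2^{n+1}/n^3$.
For an arbitrary $f$, Theorem~\ref{partition}(a) bounds the width by
\[
\frac{2^{n+1}}{n^3}+9.95\cdot\frac{2^n}{m^2},
\]
which is at most $10\cdot2^n/n^2$ for large $n$.

If $f$ is uniformly random, then each $X^z$ is a uniformly random subset of
$Q_m$. The width is at most $2^{m+1}+2^\ell B_m+R$, where
\[
R=\sum_{z\in Q_\ell}\max(p(X^z)-B_m,\,0).
\]
Theorem~\ref{partition}(b) gives $\EE R\le2^n/m^4$. By Markov's inequality,
$R\le2^n/n^3$ with probability $1-O(1/n)$. Since
$2^\ell B_m=(1+O(1/\log n))\,2^n/n^2$, the theorem follows.
\end{proof}

\subsection{Corollaries}

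Theorem~\ref{partition} also closes the gap between the bounds
of~\cite{AGGJK}.

\begin{cor}
For large $n$, every subset of $Q_n$ has an exact cover by at most
$10\cdot2^n/n^2$ hyperplanes. For almost every subset, the smallest exact cover
has $(1+o(1))2^n/n^2$ hyperplanes.
\end{cor}

\begin{proof}
The whole cube is covered by two hyperplanes, and every other flat $F$ is cut
out by the hyperplane $h_F=0$. So the upper bounds follow from
Theorem~\ref{partition} and Markov's inequality. A nonempty hyperplane section
of $Q_n$ is determined by a list of $n$ of its points, with repetitions
allowed, which span its affine hull. Hence at most $(2^{n^2}+1)^w$ sets have an
exact cover by at most $w$ hyperplanes, and this gives the lower bound.
\end{proof}

Weights at the output gate affect only the constant.

\begin{cor}
For large $n$, every Boolean function of $n$ variables is the strict majority
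of at most $20\cdot2^n/n^2$ threshold gates.
\end{cor}

\begin{proof}
Partition $f^{-1}(1)$ into $p\le10\cdot2^n/n^2$ flats. For each part $F$, take
the two gates which test $h_F(x)\ge0$ and $h_F(x)\le0$. Exactly $p+f(x)$ of
these $2p$ tests succeed at $x$.
\end{proof}

Finally, for biased random functions the leading constant is the entropy.

\begin{cor}
Fix $0<\rho<1$, and put $\eta=-\rho\log\rho-(1-\rho)\log(1-\rho)$. Let the
values of $f$ be independent, each equal to $1$ with probability $\rho$. Then,
for either activation, $W(f)=(\eta+o(1))\,2^n/n^2$ with probability $1-o(1)$.
\end{cor}

\begin{proof}
Fix a small $\varepsilon>0$. By the law of large numbers, with probability
$1-o(1)$ the function drawn is one whose individual probability is at most
$2^{-(\eta-\varepsilon)2^n}$. By \eqref{few}, at most
$2^{(\eta-2\varepsilon+o(1))2^n}$ functions have
$W(f)\le(\eta-2\varepsilon)2^n/n^2$. This proves the lower bound.

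For the upper bound we modify Lemma~\ref{dictionary}. Call a pattern $P$ on a
block of size $s$ {\em ordinary} if $|P|$ differs from $\rho s$ by at most
$s^{2/3}$, and call both patterns on a one-point block ordinary. Let $M$ be the
number of ordinary patterns on a block of size $s$, so that
$M=2^{(\eta+o(1))s}$. Replace $t$ by $\lceil\log M\rceil+\lceil2q\ln q\rceil$.
The proof of the lemma now gives $\log|\mathcal D|\le(\eta+o(1))q^3$. It also
gives the same bound as before on the number of parts, for every set all of
whose patterns are ordinary.

Take $q=\lfloor((1-\varepsilon)n/\eta)^{1/3}\rfloor$, and let $X\subset Q_n$
contain each point independently with probability $\rho$. In each row of $X$,
set aside as single points all points which belong to a pattern that is not
ordinary, and partition the rest as above. By Hoeffding's inequality, the
expected number of points set aside is at most $2^{n+1}\exp(-2s^{1/3})$, which
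is $o(2^n/n^4)$. The rows are independent and identically distributed, and
$|\mathcal D|\le2^{(1-\varepsilon+o(1))n}$. So the proof of
Theorem~\ref{partition}(b) applies, with
\[
B_n=\Bigl(\frac{\eta}{1-\varepsilon}+o(1)\Bigr)\frac{2^n}{n^2}.
\]
We conclude as in the proof of Theorem~\ref{main}, and let $\varepsilon$ tend
to $0$.
\end{proof}

We do not know whether $W(f)\le(1+o(1))2^n/n^2$ holds for every $f$. In our
argument, the whole loss of the factor $10$ occurs where an arbitrary set $A_D$
has to be handled by Lemma~\ref{stars} instead of Lemma~\ref{odlyzko}.

\end{document}
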